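\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=25truemm]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\uAut}{\underline{\mathrm{Aut}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fn}{\mathfrak{n}}
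\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\oG}{\overline{G}}
\newcommand{\oP}{\overline{P}}
\newcommand{\oK}{\overline{K}}
\newcommand{\tW}{\mathsf{W}}
\newcommand{\tS}{\mathsf{S}}
\newcommand{\tH}{\mathsf{H}}
\newcommand{\tK}{\mathsf{K}}
\newcommand{\tM}{\mathsf{M}}
\newcommand{\lto}{\longrightarrow}
\newcommand{\onto}{\twoheadrightarrow}

\title{\bf The local fundamental group scheme of an affine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be the complement of $n\ge 1$ points in a smooth proper curve of $p$-rank $\gamma$ over an algebraically closed field of characteristic $p\ge 5$. Otabe's purely inseparable analogue of the Abhyankar conjecture predicts that the integer $\gamma+n-1$ determines the finite quotients of the local fundamental group scheme of $U$. We prove that it determines the group scheme itself up to isomorphism. To this end, we show that Nori's fundamental group scheme of $U$ is projective, and we decide exactly which finite local embedding problems over $U$ have a surjective solution. The results on local group schemes also hold over root stacks.
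\end{abstract}

\section{Introduction}

\subsection{Embedding problems over affine curves}

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$ be a smooth proper connected curve over $k$ of genus $g$ and $p$-rank $\gamma$, and let $U\subset X$ be the complement of $n\ge 1$ points.

An \textit{embedding problem} for a profinite group, or group scheme, $\pi$ consists of two surjections $\overline{\phi}:\pi\onto\oG$ and $G\onto\oG$ with $G$ finite. Its \textit{kernel} is $\Ker(G\to\oG)$. A \textit{solution} is a lifting $\pi\to G$ of $\overline{\phi}$, and a solution is \textit{proper} if it is surjective. We call $\pi$ \textit{projective} if every embedding problem has a solution. For the \'etale fundamental group, the work on Abhyankar's conjecture~\cite{ab57} led to the following result. Here $p(G)$ is the subgroup generated by the Sylow $p$-subgroups of $G$.

\begin{thm}(Serre, Raynaud, Harbater, Pop, cf.~\cite{se90,ra94,ha94,po95})\label{thm:etale}
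The group $\pi_1^{\et}(U)$ is projective, and every embedding problem whose kernel $N$ satisfies $N=p(N)$ has a proper solution. A finite group $G$ is a quotient of $\pi_1^{\et}(U)$ if and only if $G/p(G)$ is generated by $2g+n-1$ elements.
\end{thm}

This does not describe the group $\pi_1^{\et}(U)$ itself. Its set of finite quotients depends only on $2g+n$, whereas Tamagawa~\cite{ta99} recovered both $g$ and $n$ from its isomorphism class.

\subsection{Main theorems}

Nori's fundamental group scheme $\pi^{\rm N}(U)$~\cite{no82} classifies pointed torsors under arbitrary finite $k$-group schemes. Its maximal pro-local quotient $\pi^{\loc}(U)$ classifies torsors under the finite \textit{local}, i.e.\ connected, ones. For a local or pro-local group scheme $G$, we put
\[
r(G)=\dim_{\mathbb{F}_p}\Hom(G,\mu_p).
\]
If $G$ is finite, then $r(G)\le r$ means that the character group of $G$ embeds into $(\mathbb{Q}_p/\mathbb{Z}_p)^{\oplus r}$. Otabe observed that $r(\pi^{\loc}(U))=\gamma+n-1$ and raised the following question.

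\begin{ques}(Purely inseparable Abhyankar conjecture, cf.~\cite[Question 3.3]{ot18})\label{ques:PIAC}
Is every finite local $k$-group scheme $G$ with $r(G)\le\gamma+n-1$ a quotient of $\pi^{\loc}(U)$?
\end{ques}

In \cite{ot19}, he treated embedding problems with solvable kernel, over $U$ and over root stacks, and so answered the question for solvable $G$. Otabe--Tonini--Zhang~\cite{otz} answered it for the affine line and non-abelian simple $G$ when $p>5$. Our main result is that the invariant in Question \ref{ques:PIAC} is the only invariant of $\pi^{\loc}(U)$.

\begin{thm}(cf.~Theorem \ref{thm:iso})\label{int:iso}
Suppose that $p\ge 5$. Let $U$ and $U'$ be smooth connected affine curves over $k$, with invariants $(\gamma,n)$ and $(\gamma',n')$. Then
\[
\pi^{\loc}(U)\simeq\pi^{\loc}(U')\quad\Longleftrightarrow\quad\gamma+n=\gamma'+n'.
\]
Moreover, any two surjections from $\pi^{\loc}(U)$ onto the same finite group scheme differ by an automorphism of $\pi^{\loc}(U)$.
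\end{thm}

Thus $U$ has the same local fundamental group scheme as the projective line with any $\gamma+n$ points removed. For example, a once-punctured curve of $p$-rank zero, of any genus, has the same local fundamental group scheme as $\mathbb{A}^1_k$. The theorem rests on the following two counterparts of Theorem \ref{thm:etale}. The first concerns all finite group schemes.

\begin{thm}(cf.~Theorem \ref{thm:proj})\label{int:proj}
If $p\ge 5$, then $\pi^{\rm N}(U)$ is projective. In other words, $H^1_{\rm fppf}(U,G)\to H^1_{\rm fppf}(U,\oG)$ is surjective for every surjection $G\onto\oG$ of finite $k$-group schemes.
\end{thm}

For the second, choose a subset $\Sigma\subsetneq X\setminus U$, and let $\fX$ be the system of root stacks of $U\cup\Sigma$ of $p$-power order along $\Sigma$. If $\Sigma=\emptyset$, then $\fX=U$.

\begin{thm}(cf.~Theorem \ref{thm:EP})\label{int:EP}
Suppose that $p\ge 5$. Let $G\onto\oG$ be a surjection of finite local $k$-group schemes. A surjection $\pi^{\loc}(\fX)\onto\oG$ lifts to a surjection onto $G$ if and only if $r(G)\le\gamma+n-1$.
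\end{thm}

For $p\ge5$, this removes the solvability hypothesis from the main theorem of \cite{ot19}. Taking $\oG=1$, and using \cite[Lemma 4.18]{ot19} for representability, we obtain the following.

\begin{cor}
If $p\ge 5$, then Question \ref{ques:PIAC} and its stacky refinement \cite[Question 1.7]{ot19} have affirmative answers for all finite local group schemes.
\end{cor}

Let us describe the method. The essential case is that of a non-abelian minimal normal kernel $N$, which has height one. Liftings of a torsor are then connections with vanishing $p$-curvature. This is a nonlinear equation, and it has to be solved without creating poles. Even a lifting which need not be surjective cannot be obtained by reduction to solvable kernels: in the second Frobenius kernel of $\mathrm{SL}_2$, the first one has no proper supplement.

We distinguish two cases according to the centroid of $[\Lie N,\Lie N]$. If it is non-reduced, we construct a retraction from all connections onto the flat ones, and the poles are removed by strong approximation. If it is reduced, then $N$ is built from a simple Lie algebra. The classical ones are handled by Steinberg's theorem. For the others, we show that the stabilizer of the standard filtration is a proper supplement to $N$. Finally, we enlarge the image of a lifting by placing it in an explicit polynomial family and specializing.

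\begin{rem}
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item The hypothesis $p\ge 5$ enters only through the results on simple Lie algebras in \S\S\ref{subsec:simple}--\ref{subsec:rigid}. We do not treat $p=2,3$.
\item For non-abelian $G$, a torsor over a root stack need not be tamely ramified in the sense of Biswas--Borne (cf.~\cite[Remark 4.17]{ot19}). We make no claim about the version of the problem \cite[Question 1.6]{ot19} which uses that notion.
\end{enumerate}
\end{rem}

The paper is organized as follows. In \S\ref{sec:conn}, we describe liftings by connections and construct the polynomial families. In \S\ref{sec:Lie}, we study minimal normal subgroup schemes. Theorems \ref{int:proj} and \ref{int:EP} are proved in \S\ref{sec:EP}, and Theorem \ref{int:iso} in \S\ref{sec:iso}.

\section*{Notation}

From now on $p\ge 5$. A subgroup means a closed subgroup scheme, and $|G|=\dim_k k[G]$. Torsors and cohomology are taken in the fppf topology. Lie algebras and representations are finite dimensional. The twist of a $G$-module $M$ by a $G$-torsor $P$ is denoted by $M_P$. We write $\alpha(M)$ for the Frobenius kernel of the vector group $M$. For an element $x$ of a restricted Lie algebra, $\langle x\rangle$ is the span of $x,x^{[p]},x^{[p^2]},\dots$, and $x$ is \textit{$p$-nilpotent} if one of these vanishes. We freely use the equivalence between group schemes of height one and restricted Lie algebras~\cite[II, \S7]{dg70}.

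We write $U\cup\Sigma=\Spec R$ and $K=k(U)$. The completions at a closed point $v$ are $\scrO_v\subset K_v$. We put $K'=K^{1/p}$, fix $t\in K'\setminus K$, and let $\partial=d/dt$. Thus $K'=K(t)$ and $K=\Ker\partial$.

\section{Torsors and connections}\label{sec:conn}

\subsection{Local fundamental group schemes of root stacks}

Let $\fX_a$ be the root stack of $\Spec R$ of order $p^a$ along $\Sigma$. By a torsor over $\fX$ we mean a torsor over some $\fX_a$, identified with its pullbacks to the later stacks. Accordingly, we put $H^i(\fX,-)=\varinjlim_a H^i(\fX_a,-)$ and $\pi^{\loc}(\fX)=\varprojlim_a\pi^{\loc}(\fX_a)$.

\begin{prop}(cf.~\cite[Corollary 4.3, Lemmas 4.28 and 4.29, Proposition C.2]{ot19})\label{prop:basic}
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item For $G$ finite local, $\Hom(\pi^{\loc}(\fX),G)=H^1(\fX,G)$.
\item We have $r(\pi^{\loc}(\fX))=\gamma+n-1$ and $H^2(\fX,\mu_p)=0$.
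\item If $\mathcal{N}$ is a twisted form of $\alpha_p^d$ over $\fX$ with $d>0$, then $H^2(\fX,\mathcal{N})=0$, and the $k$-vector space $H^1(\fX,\mathcal{N})$ has countably infinite dimension.
\end{enumerate}
\end{prop}

The \textit{image} of a torsor $P$ under a finite local group scheme is the image of the corresponding homomorphism. It is the smallest subgroup $H$ to which $P$ reduces. A reduction to $H$ is a section of the finite radicial morphism $P/H\to\fX_a$. As $\fX_a$ is regular, such a section is unique, and it exists as soon as it exists over $K$. Hence the image can be computed over $K$.

\subsection{Liftings as flat connections}\label{subsec:conn}

For the rest of this section, we fix an exact sequence of finite $k$-group schemes
\begin{equation}\label{eq:ext}
1\lto N\lto G\lto\oG\lto 1
\end{equation}
with $N$ of height one, and we put $\fn=\Lie N$. Let $\oP$ be a $\oG$-torsor over $U$. A \textit{lifting} of $\oP$ is a $G$-torsor $P$ together with an isomorphism $P/N\simeq\oP$.

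Put $U^{1/p}=\Spec\scrO(U)^{1/p}$. The $p$th power isomorphism $\scrO(U)^{1/p}\simeq\scrO(U)$ identifies $G$-torsors over $U^{1/p}$ with torsors over $U$ under the Frobenius twist $G^{(1)}$. It turns the pullback of a torsor to $U^{1/p}$ into its pushout along the Frobenius $G\to G^{(1)}$. The latter factors through a homomorphism $j:\oG\to G^{(1)}$. Hence $j_*\oP$ defines a $G$-torsor $Q$ over $U^{1/p}$ which lifts the pullback of $\oP$. Every lifting of $\oP$ over $U$, $K$, $\scrO_v$ or $K_v$ pulls back to the corresponding base change of $Q$.

Let $B$ be a $K$-algebra. A \textit{connection over $B$} is a $G$-invariant $B$-linear derivation $D$ of $\scrO(Q_{K'})\otimes_KB$ which restricts to $1\otimes\partial\otimes 1$ on the subring $\scrO(\oP_K)\otimes_KK'\otimes_KB$. The difference of two connections lies in $\fn_Q\otimes_KB$, where $\fn_Q$ is taken over $K'$. The \textit{$p$-curvature} $D^p$ lies there too, and it commutes with $D$. We call $D$ \textit{flat} if $D^p=0$. By Cartier descent~\cite[Theorem 5.1]{ka70}, the kernel of a flat connection is the coordinate ring of a lifting over $B$. Every lifting over $K$ or $K_v$ arises in this way.

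For $A\in\fn_Q\otimes_KB$, Jacobson's formula reads
\begin{equation}\label{eq:jac}
(D+A)^p=D^p+A^{[p]}+(\ad D)^{p-1}(A)+\cdots,
\end{equation}
where each omitted term is a multiple of a bracket of at least two of the elements $(\ad D)^i(A)$.

\begin{lem}\label{lem:extend}
Let $P$ be a $G$-torsor over $\fX_a$, let $D$ be the flat connection over $K$ which it defines, and put $\Lambda=\Gamma(\fX_a,\fn_P)$. Suppose that $D+A$ is flat and that $A\,dt\in\Lambda\otimes_R\Omega^1_{R^{1/p}}$. Then the lifting of $P/N$ defined by $D+A$ extends over $\fX_a$. The same holds with $\scrO_v$, $K_v$ and $\fX_a\otimes_R\scrO_v$ in place of $R$, $K$ and $\fX_a$.
\end{lem}

\begin{proof}
The restricted Lie algebra $\Lambda$ is finite projective over $R$. The corresponding $R$-group scheme $\mathcal{N}$ of height one acts on $P$ by automorphisms which are trivial on $P/N$. By Cartier descent, $A\,dt$ defines an $\mathcal{N}$-torsor over $R$. The twist of $P$ by this torsor is the required extension.
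\end{proof}

\begin{lem}\label{lem:local}
A $\oG$-torsor over $\fX_a$ has a lifting over $\fX_{a+1}\otimes_R\scrO_v$ for every closed point $v$ of $\Spec R$.
\end{lem}

\begin{proof}
The classifying stack $\mathcal{B}N$ is smooth, having an atlas of the form $\mathrm{GL}_d/N$. Hence $\mathcal{B}G\to\mathcal{B}\oG$ is smooth. The infinitesimal neighbourhoods of the residual gerbe at $v$ have no higher coherent cohomology. Therefore a lifting over the residual gerbe extends to all of them, and thus, $G$ being finite, over $\fX_{a+1}\otimes_R\scrO_v$. This settles the case $v\notin\Sigma$. For $v\in\Sigma$, it remains to show that for any $\rho:\mu_{p^a}\to\oG$, the composite $\rho\circ[p]:\mu_{p^{a+1}}\to\oG$ lifts to $G$.

We apply the above formalism to the curve $\Spec k[s^{\pm1}]$, with $t=s^{1/p}$. Let $\mathbb{G}_m$ act on $t$ with weight $p^a$. The quotients of $\Spec k[s^{\pm1}]$ and $\Spec k[t^{\pm1}]$ are $\mathcal{B}\mu_{p^{a+1}}$ and $\mathcal{B}\mu_{p^a}$. So $\rho\circ[p]$ defines an equivariant torsor $\oP$, and $j\circ\rho$ makes the associated torsor $Q$ equivariant in a compatible way. Connections exist \'etale locally by smoothness, hence on the whole affine curve. As $\mathbb{G}_m$ is linearly reductive, there is a connection $D$ for which $\theta=tD$ is invariant.

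The element $b=\theta^p-\theta=t^pD^p$ is an invariant section of $\fn_Q$ commuting with $\theta$. The invariant sections form a finite dimensional restricted Lie algebra over $k$. The endomorphism $c\mapsto c-c^{[p]}$ of the vector group $\langle b\rangle$ over $k$ is \'etale, hence surjective. If $c-c^{[p]}=b$, then $(\theta+c)^p=\theta+c$. Thus $D+t^{-1}c$ is flat, and it defines an equivariant lifting of $\oP$. This is a lifting of $\rho\circ[p]$.
\end{proof}

\subsection{Polynomial families of liftings}

Let $P$ be a $G$-torsor over $K$ with associated connection $D$. Then $\fn_Q=\fn_P\otimes_KK'$, and $\ad D$ acts on it as $\partial$. Let $T$ be a variable.

\begin{lem}\label{lem:family}
For every $x\in\fn_P$ there is a polynomial $A(T)\in\langle x\rangle\otimes_KK'[T]$ such that $D+A(T)$ is a flat connection over $K[T]$, $A(0)=0$, and
\[
A(1)\in K^{\times}x+\langle x^{[p]}\rangle\otimes_KK'.
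\]
\end{lem}

\begin{proof}
Since $\langle x\rangle$ is abelian, (\ref{eq:jac}) shows that for $A\in\langle x\rangle\otimes K'[T]$ the $p$-curvature of $D+A$ is the additive expression $\psi(A)=A^{[p]}+\partial^{p-1}A$. Choose $m\ge 1$ such that $C=\langle x^{[p^m]}\rangle$ equals $\langle x^{[p^{m+1}]}\rangle$. Then the $p$-map $C\otimes K'\to C$ is bijective. Define an additive map $\sigma:C\to C$ by $\sigma(B^{[p]})=-\partial^{p-1}B$. It satisfies $\sigma(c^pz)=c\,\sigma(z)$ for $c\in K$.

For $f\in K$, put $A_0=fx$ and $A_{i+1}=t^{p-1}A_i^{[p]}$. Then
\[
\partial^{p-1}A_0=0,\qquad\partial^{p-1}A_{i+1}=-A_i^{[p]},\qquad A_{m-1}^{[p]}=f^{p^m}y,
\]
where $y\in C$ does not depend on $f$. Take $l$ with $p^l>\dim C$. The map $f\mapsto\sigma^{l+m}(f^{p^m}y)$ from $K$ to $C$ is semilinear with respect to the isomorphism $K^{p^l}\simeq K$. As $[K:K^{p^l}]=p^l$, we can choose $f\ne0$ in its kernel. Put $z_i=\sigma^i(f^{p^m}y)$, and define $B_i\in C\otimes K'$ by $B_i^{[p]}=z_i$. Thus $\partial^{p-1}B_i=-z_{i+1}$ and $z_{l+m}=0$. Set
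\[
A(T)=\sum_{i=0}^{m-1}T^{p^{l+i}}A_i-\sum_{i=0}^{l+m-1}T^{p^{l+m-i-1}}B_i.
\]
After applying $\psi$, each of the two sums telescopes to $T^{p^{l+m}}z_0$. Hence $\psi(A(T))=0$. All coefficients other than $A_0$ lie in $\langle x^{[p]}\rangle\otimes K'$.
\end{proof}

The next result plays the role of Hilbert's irreducibility theorem. From now on, the twists $\fn_P$ are taken over $K$.

\begin{prop}\label{prop:enlarge}
Suppose that $G$ is local. Let $P$ be a $G$-torsor over $\fX$ with image $H$, and let $x\in\fn_P$. Then $P/N$ has a lifting over $\fX$ whose image $H_1$ has the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item $H\subseteq H_1$ and $x\in\Lie(H_1\cap N)_P+\langle x^{[p]}\rangle$.
\item If $H_1=G$ and $x\notin\langle x^{[p]}\rangle$, then the surjections $\pi^{\loc}(\fX)\onto G$ which lift $P/N$ have at least $\#k$ distinct kernels.
\end{enumerate}
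\end{prop}

\begin{proof}
Let $\calP$ be the $G$-torsor over $K[T]$ defined by Lemma \ref{lem:family}, and let $\calP_\eta$ be its fibre at $\eta\in K$. For a large power $q$ of $p$, the torsor $P$ has a point over $K^{1/q}$. Since $\calP$ and $P$ become isomorphic over $K'[T]$, the torsor $\calP$ is given by a cocycle
\[
c\in G(B[T]),\qquad B=K^{1/q}\otimes_KK^{1/q}.
\]
Any reduction of $\calP_\eta$ contains its unique $K^{1/q}$-point. Hence the image of $\calP_\eta$ is the smallest subgroup through which $c(\eta)$ factors. Let $H_1$ be the smallest subgroup through which $c$ factors. It contains the images of all the $\calP_\eta$, in particular $H$.

The $H_1$-reductions of $\calP_0=P$ and of $\calP_1$ pull back to the same reduction of $Q_{K'}$, by uniqueness. Both $D$ and $D+A(1)$ preserve its ideal, so $A(1)\in\Lie(H_1\cap N)_P\otimes K'$. Taking the coefficient of $1$ in $K'=\bigoplus_{i<p}Kt^i$, we obtain (1).

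We must realize $H_1$ as an image. As $A(0)=0$, Lemma \ref{lem:extend} shows that $\calP_\eta$ extends to a lifting over $\fX$ for all $\eta$ in some nonzero ideal of $R$. Let $\Xi$ be a $k$-subspace of this ideal of finite dimension greater than $|G|^2$. Regard $c$ as a map $k[G]\to B[T]$, with kernel $J$, and consider the $k$-variety
\[
\{(\eta,f)\in\Xi\times(k[G]\setminus J)\ |\ c(f)(\eta)=0\}.
\]
A nonzero element of $B[T]$ has finitely many zeros in $K$. So the second projection has finite fibres, and the variety has dimension at most $|G|$. For $\eta$ outside a proper closed subset of $\Xi$, the kernel of $c(\eta)$ is therefore $J$, and the image of $\calP_\eta$ is $H_1$.

Under the assumptions of (2), we have $A(T)\neq0$. If $A(\eta)\ne0$, then $\calP_\eta\not\simeq\calP_0$, because the torsor $Q_{K'}$ has no nontrivial automorphism. Let $P'$ be any $G$-torsor with image $G$, and apply the same dimension count to the $G\times G$-torsor $\calP\times P'$. We obtain a subgroup $H_2$ which contains the image of every $\calP_\eta\times P'$, and which equals it for $\eta$ outside a proper closed subset of $\Xi$. Since the $\calP_\eta$ are not all isomorphic, $H_2$ is not the graph of an automorphism of $G$. So those $\eta$ for which $\calP_\eta$ and $P'$ define surjections with the same kernel lie in a proper closed subset. As $\Xi$ is not a union of fewer than $\#k$ proper closed subsets, (2) follows.
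\end{proof}

\begin{cor}\label{cor:max}
Suppose that $G$ is local and that the image $H$ of $P$ has maximal order among the liftings of $P/N$ over $\fX$. Put $\fb=\Lie(H\cap N)$. If $C\subseteq\fn_P$ is an abelian restricted subalgebra, then every $p$-nilpotent element of $C\otimes\oK$ lies in $\fb_P\otimes\oK$. In particular, $\fb_P$ contains all $p$-nilpotent elements of $\fn_P$.
\end{cor}

\begin{proof}
In Proposition \ref{prop:enlarge}, we have $H_1=H$ for every $x\in C$. Hence $C/(C\cap\fb_P)$ is spanned by $p$th powers, and its $p$-map is bijective over $\oK$.
\end{proof}

\section{Minimal normal subgroup schemes}\label{sec:Lie}

\subsection{The centroid}

Let $G$ be a finite $k$-group scheme and $N$ a minimal normal subgroup which is local. Then $N$ equals its Frobenius kernel, and $\fn=\Lie N$ has no proper nonzero $G$-stable restricted subalgebra. If $\fn$ is abelian, its $p$-map is zero or bijective. Then $N=\alpha(M)$ for a simple $G$-module $M$, or $N$ is a power of $\mu_p$. If $G$ is local, the second possibility means that $N=\mu_p$ is central.

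Suppose that $\fn$ is not abelian, so that its center is zero. A simple $G$-submodule $\fs\subseteq\fn$ is an ideal, and it generates $\fn$ as a restricted Lie algebra. It follows that $[\fn,\fn]=[\fs,\fs]=\fs$ and that $\fn$ acts faithfully on $\fs$. As $\fs$ is perfect, its \textit{centroid} $O=\End_N(\fs)$ is commutative, and $\fs$ is a Lie algebra over $O$. The following lemma replaces Block's theorem~\cite{bl69} in our situation.

\begin{lem}\label{lem:centroid}
The algebra $O$ has no proper nonzero $G$-stable ideal, so $\Spec O$ is a homogeneous space under $G/N$. If $O$ is reduced, then $\fs\simeq L^{\oplus d}$ for a simple Lie algebra $L$, where $d=1$ if $G$ is local.
\end{lem}

\begin{proof}
If $I\ne0$ is a $G$-stable ideal, then $I\fs=\fs$. As $\fs$ is a faithful $O$-module, $I=O$.

Let $W$ be a simple quotient of the $N$-module $\fs$. Then $\fs$ embeds into $\mathrm{Ind}_N^GW$. A composition series of the ring $k[G/N]$ induces an $N$-stable filtration of $\mathrm{Ind}_N^GW$ whose graded pieces are $G(k)$-conjugates of $W$. Hence every composition factor of the $N$-module $\fs$ is also a quotient of it. If the radical of this module is nonzero, choose a simple submodule $W'$ of the radical. The composite $\fs\onto W'\hookrightarrow\fs$ is then a nonzero element of $O$ of square zero.

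So if $O$ is reduced, $\fs$ is a semisimple $N$-module, i.e.\ a direct sum of simple ideals. These correspond to the points of $\Spec O$ and are permuted transitively by $G(k)$.
\end{proof}

\subsection{Simple Lie algebras}\label{subsec:simple}

We recall the facts which we need from the classification.

\begin{thm}(Block--Wilson--Strade--Premet, cf.~\cite[Theorem 7]{ps06} and \cite[Chapter 4]{st04})\label{thm:class}
A simple Lie algebra $L$ over $k$ is of one of the following two kinds.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item $L$ is \textit{classical}, i.e.\ the quotient by its center of the Lie algebra of a simply connected almost simple algebraic group.
\item $L$ has a finite decreasing \textit{standard filtration} $(L_{(i)})$, stable under all $k$-automorphisms, for which $\fg=\gr L$ is as follows. Either $\fg$ lies between a graded simple Lie algebra of Cartan type $\tW$, $\tS$, $\tH$ or $\tK$ and the corresponding algebra $\tW(m;\underline{n})$, $\mathsf{CS}(m;\underline{n})$, $\mathsf{CH}(m;\underline{n})$ or $\tK(m;\underline{n})$, or $p=5$ and $\fg$ is a Melikian algebra $\tM(n_1,n_2)$.
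\end{enumerate}
\end{thm}

In case (1), $L$ is restricted and is generated by its root vectors, which are $p$-nilpotent. The group scheme $\uAut(L)$ is smooth, and its identity component is the adjoint group. This follows from the description of the automorphisms in \cite{st61} and of the derivations in \cite{bl62}.

In case (2), we use the usual models over the divided power algebra with basis $\prod_i x_i^{(a_i)}$, $0\le a_i<p^{n_i}$. In types $\tW$ and $\tS$ (where $m\ge3$), the elements are vector fields. In types $\tH$ and $\tK$, we represent them by generating functions, and $x_{i'}$ is the variable conjugate to $x_i$. In type $\tK$ there is one further variable $z$, of degree $2$. The bracket of functions not involving $z$ is the Poisson bracket, and that of two functions of $z$ alone is $2(f_1\partial_zf_2-f_2\partial_zf_1)$. The Melikian algebra consists of functions $f$, vector fields $\xi$ and copies $\widetilde{\xi}$ of vector fields in two variables, with the additional brackets
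\begin{gather*}
[\xi,\widetilde{\eta}]=\widetilde{[\xi,\eta]}+2\operatorname{div}(\xi)\widetilde{\eta},\qquad
[\xi,f]=\xi(f)-2\operatorname{div}(\xi)f,\qquad [f,\widetilde{\xi}]=f\xi,\\
[\widetilde{\xi},\widetilde{\eta}]=\xi_1\eta_2-\xi_2\eta_1,\qquad
[f,h]=2(h\partial_2f-f\partial_2h)\widetilde{\partial}_1+2(f\partial_1h-h\partial_1f)\widetilde{\partial}_2.
\end{gather*}
Here $\partial_i$, $1$, $\widetilde{\partial}_i$ have degrees $-3$, $-2$, $-1$, and multiplication by $x_i$ raises the degree by $3$. The lowest degree of $\fg$ is $-1$ in types $\tW,\tS,\tH$, it is $-2$ in type $\tK$, and it is $-3$ in type $\tM$. We shall use the following properties.
\begin{description}
\item[(G1)] $\fg_{-1}$ generates $\fg_{<0}$, no nonzero element of $\fg_{\ge0}$ centralizes $\fg_{-1}$, and $\fg_0,\fg_1\ne0$. Moreover, $\fg_0$ lies between $\mathfrak{sl}(\fg_{-1})$ and $\mathfrak{gl}(\fg_{-1})$, or between $\mathfrak{sp}(\fg_{-1})$ and $\mathfrak{csp}(\fg_{-1})$.
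\item[(G2)] A homogeneous derivation of $\fg$ of negative degree is either inner or of the form $\sum c_i\partial_i^q$, where $q>1$ is a power of $p$ and the sum is over variables of one degree with $p^{n_i}>q$. Each $\partial_i^q$ is a multiple of the $q$th power of a homogeneous inner derivation.
\end{description}
For the graded simple algebras, (G2) is contained in the description of their derivations in \cite[\S7.1]{st04}. It follows for $\fg$, since the simple algebra is the last term of the derived series of $\fg$ and has zero centralizer in $\fg$.

For a derivation $D$, recall Gerstenhaber's cocycle~\cite{ge64}
\[
\Sq_D(x,y)=\sum_{i=1}^{p-1}\frac{[D^ix,D^{p-i}y]}{i!\,(p-i)!}.
\]
It is the coefficient of $\varepsilon^p$ in $[\exp(\varepsilon D)x,\exp(\varepsilon D)y]$, where $\exp$ always denotes the exponential series truncated after degree $p-1$. For the restricted simple algebras, the non-triviality of such cocycles is part of Viviani's computation of their deformations (cf.~\cite{vi} and the references there). We need the following version for all $\fg$.

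\begin{lem}\label{lem:Sq}
Let $D\ne0$ be a homogeneous derivation of $\fg$ of degree $-e<0$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item There are homogeneous $x,y\in\fg$ such that $[x,y]=0$ and
\begin{equation}\label{eq:Sq}
\Sq_D(x,y)\notin[\fg_{\deg x-pe},y]+[x,\fg_{\deg y-pe}].
\end{equation}
\item If $e>1$, then $D(\fg_i)\ne0$ for some $i$ with $0<i<e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may rescale $D$. By (G2), the following three cases are exhaustive.

(a) \textit{$D=\ad w_0$, with $e=1$ in types $\tW,\tH,\tK$, or $e=2$ in type $\tK$, or $e=3$ in type $\tM$.} In types $\tW,\tM$, choose a linear function $u$ with $w_0(u)=1$. In types $\tH,\tK$ with $e=1$, choose a linear function $u$ of the symplectic variables with Poisson bracket $\{w_0,u\}=1$. In type $\tK$ with $e=2$, take $w_0=1/2$ and $u=z$. In each case, the elements $w_a=u^aw_0$ satisfy $[w_a,w_b]=(b-a)w_{a+b-1}$, and $w_p=0$. For $x=w_2$ and $y=w_{p-1}$, we get $[x,y]=0$ and
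\[
\Sq_D(x,y)=[2w_1,w_0]-[w_0,w_1]=-3w_0\neq0.
\]
The two degrees in (\ref{eq:Sq}) are $(1-p)e$ and $-2e$. The corresponding components vanish, except for $\fg_{-2}$ in type $\tK$ with $e=1$. That component consists of the constants, which commute with $x$.

(b) \textit{$D=\sum c_i\partial_i^q$, where $q>1$, or where $q=1$ and the type is $\tS$.} We may assume that $c_1=1$. If $q=1$, we choose linear coordinates such that $D=\partial_1$. Put $u=x_1^{(q)}$. Then $Du=1$ and $u^p=0$, and $x_1\partial_1u=0$ if $q>1$. Define
\[
(\xi,\eta)=
\begin{cases}
(\partial_2,\ x_2\partial_3)&\text{in type $\tS$},\\
(x_1^2\partial_1,\ x_1\partial_1)&\text{in types $\tW,\tM$},\\
(x_1,\ x_1x_{1'})&\text{in types $\tH,\tK$, if $x_1\ne z$},\\
(z^2,\ z)&\text{in type $\tK$, if $x_1=z$}.
\end{cases}
\]
Then $D\xi=D\eta=0$ and $[\xi,\eta]\ne0$. The elements $x=u^2\xi$ and $y=u^{p-2}\eta$ belong to the graded simple algebra, and
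\[
[(u+\varepsilon)^2\xi,(u+\varepsilon)^{p-2}\eta]=(u+\varepsilon)^p[\xi,\eta]=\varepsilon^p[\xi,\eta].
\]
Indeed, $u$ is not differentiated in type $\tS$, and in the other types every term involving $\partial_1u$ has a factor $x_1$. Thus $[x,y]=0$ and $\Sq_D(x,y)=[\xi,\eta]\neq0$. Both degrees in (\ref{eq:Sq}) are at most $-2e$, so the right-hand side is zero.

(c) \textit{Type $\tM$ with $e\le 2$.} If $e=1$, a unimodular change of the linear coordinates gives $D=\ad\widetilde{\partial}_1$. As in \cite[\S3]{vi}, take the commuting elements $x=x_1\partial_2$ and $y=x_1\widetilde{\partial}_2$. Applying $D$ repeatedly gives
\[
x\mapsto\widetilde{\partial}_2\mapsto1\mapsto-\partial_1\mapsto0,\qquad
y\mapsto x_1\mapsto-x_1\partial_1\mapsto\widetilde{\partial}_1\mapsto0.
\]
So $\Sq_D(x,y)=\partial_1$, while the right-hand side of (\ref{eq:Sq}) is $[x,\fg_{-3}]=k\partial_2$. If $e=2$, then $D=\ad1$. Take the commuting elements $x=x_2\widetilde{\partial}_1$ and $y=x_1^2\widetilde{\partial}_1$. Now
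\[
x\mapsto x_2\partial_1\mapsto0,\qquad y\mapsto x_1^2\partial_1\mapsto4x_1\mapsto8\widetilde{\partial}_2\mapsto8\partial_2.
\]
So $\Sq_D(x,y)=-\partial_1/3$, while the right-hand side is zero.

(2) In case (b), apply $D$ to $u\partial_1$ in types $\tW,\tM$, to $u\partial_2$ in type $\tS$, and to $ux_i$ with $x_i\ne z$ in types $\tH,\tK$. The last choice, with $u=z$, also covers type $\tK$ with $e=2$. In type $\tM$ with $e=2,3$, the derivation $D$ is nonzero on $\fg_1=kx_1+kx_2$.
\end{proof}

\subsection{Rigidity of the standard filtration}\label{subsec:rigid}

Let $L$ be a non-classical simple Lie algebra, and denote its standard filtration by $\mathcal{F}$. Let $\mathcal{A}=\uAut(L)$, and let $\mathcal{A}^+$ be the stabilizer of $\mathcal{F}$. Let $\fn\subseteq\Der L$ be the restricted subalgebra generated by $L$, and $N\subseteq\mathcal{A}$ the corresponding normal subgroup of height one. Put $N^+=N\cap\mathcal{A}^+$ and $\fn^+=\Lie N^+$. Note that $N^+\ne N$.

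Automorphism group schemes of algebras of Cartan type were studied by Waterhouse~\cite{wa71} and Skryabin~\cite{sk}. We give a direct proof of the property which we use.

\begin{prop}\label{prop:rigid}
We have $\mathcal{A}=N\cdot\mathcal{A}^+$.
\end{prop}

\begin{proof}
We say that $f\in\End(L)$ has degree $\ge d$ if $f(L_{(i)})\subseteq L_{(i+d)}$ for all $i$, and similarly for bilinear maps. Put $\delta f(x,y)=[fx,y]+[x,fy]-f[x,y]$. We first note that
\begin{equation}\label{eq:correct}
\text{if $d\le0$ and $\delta f$ has degree $\ge d$, then $f\in\fn+\End(L)_{\ge d}$.}
\end{equation}
Indeed, if $f$ has degree less than $d$, its leading term is a derivation of $\fg$ of negative degree. By (G2), this is also the leading term of an element of $\fn$. We subtract that element and repeat.

The orbit $Y=\mathcal{A}/\mathcal{A}^+$ of $\mathcal{F}$ in the flag variety of $L$ has only one point, by Theorem \ref{thm:class}. Its points with values in any $k$-algebra are Lie algebra filtrations. A tangent vector is thus a filtration $(1+\varepsilon f)\mathcal{F}$ with $\delta f$ of degree $\ge0$. By (\ref{eq:correct}), the tangent space of $Y$ is $\fn/\fn^+$. Let $s$ be its dimension. As $Y$ is a homogeneous space, its ring has the form $k[y_1,\dots,y_s]/(y_i^{p^{e_i}})$ by \cite[III, \S3, 6.1]{dg70}. The closed subscheme $N/N^+$ has length $p^s$. If it differs from $Y$, then some $e_i$ is at least $2$. In that case $Y$ has a point $\varphi\mathcal{F}$ over $k[\varepsilon]/(\varepsilon^{p+1})$ with nonzero tangent vector, where $\varphi$ is a linear map congruent to $1$ modulo $\varepsilon$. We show that no Lie algebra filtration of this form exists.

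We may multiply $\varphi$ on the right by maps preserving $\mathcal{F}$. We may also multiply it on the left by $\exp(\varepsilon^iE)$ with $E\in\fn$ and $i\ge2$, since this is an automorphism modulo $\varepsilon^{p+1}$. By (\ref{eq:correct}), we can arrange that $\varphi\equiv1+\varepsilon D$ modulo $\varepsilon^2$, where $D\in\fn$ has degree $-e<0$. Suppose that $\varphi\equiv\exp(\varepsilon D)(1+\varepsilon^if)$ modulo $\varepsilon^{i+1}$ with $2\le i<p$. As $\exp(\varepsilon D)$ is an automorphism modulo $\varepsilon^p$, the map $\delta f$ has degree $\ge0$. By (\ref{eq:correct}), the two operations allow us to remove $f$. Hence we may assume that $\varphi=\exp(\varepsilon D)+\varepsilon^pf$. Then
\[
\varphi^{-1}[\varphi x,\varphi y]=[x,y]+\varepsilon^p(\Sq_D+\delta f)(x,y),
\]
so $\Sq_D+\delta f$ has degree $\ge0$. In particular, $\delta f$ has degree $\ge-pe$, and by (\ref{eq:correct}) we may assume the same of $f$. Taking components of degree $-pe$, we get $\Sq_{\overline{D}}=-\delta\overline{f}$ on $\fg$, where $\overline{D}\ne0$ is the leading term of $D$ and $\overline{f}$ is homogeneous of degree $-pe$. This contradicts Lemma \ref{lem:Sq}(1).
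\end{proof}

Let $L^{\dagger}\subseteq L_{(0)}$ be the inverse image of $[\fg_0,\fg_0]$. It is a nonzero ideal of $L_{(0)}$.

\begin{lem}\label{lem:generate}
If a Lie subalgebra $\fb\subseteq\fn$ contains $L^{\dagger}$ and is not contained in $\fn^+$, then it contains $L$.
\end{lem}

\begin{proof}
The subalgebra $\gr\fb\subseteq\Der\fg$ contains $\fg_{>0}$, $[\fg_0,\fg_0]$ and a nonzero element of negative degree. By Lemma \ref{lem:Sq}(2), the largest negative degree occurring in it is $-1$. Derivations of this degree are inner, and $\fg_{-1}$ is irreducible under $[\fg_0,\fg_0]$. So $\fg_{-1}\subseteq\gr\fb$. By (G1), the ideal $\gr(\fb\cap L)$ of $\gr\fb$ contains $[\fg_{-1},[\fg_{-1},\fg_1]]=\fg_{-1}$, hence all of $\fg_{<0}$. Thus $L=(\fb\cap L)+L_{(0)}$. As $L$ is simple, the Poincar\'e--Birkhoff--Witt theorem gives
\[
L=\mathcal{U}(L)L^{\dagger}=\mathcal{U}(\fb\cap L)\,\mathcal{U}(L_{(0)})L^{\dagger}\subseteq\fb.\qedhere
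\]
\end{proof}

\section{Embedding problems}\label{sec:EP}

\subsection{Existence of liftings}

We begin with solvable kernels, where the argument is that of \cite[Lemma 4.31]{ot19}.

\begin{lem}\label{lem:solv}
Let $H$ be an affine $k$-group scheme of finite type and $N$ a solvable normal subgroup of height one. Suppose that $H$ is connected or that $\Sigma=\emptyset$. Then every $H/N$-torsor over $\fX$ lifts to $H$.
\end{lem}

\begin{proof}
Filtering $\Lie N$ by the derived series and by the spans of the iterated $p$th powers, we may assume that $N$ is $\alpha_p^d$ or $\mu_p^d$. The obstruction lies in $H^2(\fX,\mathcal{N})$, where $\mathcal{N}$ is the twist of $N$ by the given torsor. By Proposition \ref{prop:basic}, this group vanishes if $N=\alpha_p^d$. It also vanishes if $N=\mu_p^d$ and $H$ is connected, since $N$ is then central.

In the remaining case, $\fX=U$ and $\mathcal{N}$ is split by a finite \'etale cover $f:Y\to U$. The trace $f_*f^*\mathcal{N}\to\mathcal{N}$ is surjective, and its kernel $\mathcal{N}_1$ is finite flat of height one. We have $H^2(U,f_*f^*\mathcal{N})=H^2(Y,\mu_p)^d=0$. Moreover, $H^3(U,\mathcal{N}_1)=0$, because the cohomology of a commutative group scheme of height one is computed by a complex of coherent sheaves in degrees $1$ and $2$~\cite[III, \S5]{mi06}. Hence $H^2(U,\mathcal{N})=0$.
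\end{proof}

\begin{prop}\label{prop:retract}
In (\ref{eq:ext}), let $N$ be a non-abelian local minimal normal subgroup whose centroid $O$ is non-reduced. Let $\oP$ be a $\oG$-torsor over $\fX$ whose restriction to $U$ defines a surjection $\pi^{\rm N}(U)\onto\oG$. Then $\oP$ has a lifting over $\fX$.
\end{prop}

\begin{proof}
Let $E=O_{\oP}$, a finite $K$-algebra. We claim that all its residue fields are inseparable over $K$. Put $Y=\oP_U/\oG^0$, a connected \'etale Galois cover of $U$, and let $H\subseteq\oG^0$ be the image of the torsor $\oP_U\to Y$. By uniqueness, $\oG(k)$ normalizes $H$ and preserves the $H$-reduction. The latter is therefore an $H\rtimes\oG(k)$-reduction of $\oP_U$, whence $H=\oG^0$. By Lemma \ref{lem:centroid}, each component of $\Spec O$ is the quotient of $\oG^0$ by a proper subgroup. Its twist is thus radicial over $k(Y)$ and has no $k(Y)$-point. This proves the claim.

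Since $[K:K^p]=p$, every finite inseparable extension of $K$ contains $K'$. Hence there is $\tau\in E$ such that $\tau^p-t^p$ is nilpotent. The element
\[
u=1\otimes t-\tau\otimes1\in E\otimes_KK'
\]
is nilpotent and satisfies $\partial u=1$. The twist $\fs_Q$ is a Lie algebra over $E\otimes_KK'$, and every connection acts on this ring by $\partial$.

Let $\bA$ be the restricted product of the $K_v$ over the closed points $v$ of $\Spec R$. Choose local liftings $P_v$ by Lemma \ref{lem:local}, and let $D_v$ be the associated flat connections. For almost all $v$, the derivation $D_v$ preserves the coordinate ring of $Q$ over $\scrO_v^{1/p}$. So $(D_v)_v$ is a flat connection over $\bA$. Connections are the solutions of a system of affine linear equations over $K$. Hence they exist over $K$, and since $K$ is dense in $\bA$, those over $K$ are dense in those over $\bA$.

We shall construct a continuous retraction $\Phi$ from the connections over $\bA$ onto the flat ones which preserves the connections over $K$. It is the composite of three kinds of corrections.

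\textit{Step 1: moving the $p$-curvature into $\fs$.} Put $\fn_0=\fs$, and let $\fn_{i+1}$ be spanned by $\fn_i$ and its $p$th powers. These are $G$-stable ideals which exhaust $\fn$. Choose $y_1,\dots,y_s\in(\fn_i)_Q$ whose $p$th powers form a $K'$-basis of $(\fn_{i+1}/\fn_i)_Q$. Suppose that $D^p\in(\fn_{i+1})_Q\otimes\bA$, and write
\[
D^p\equiv\sum_lc_l\,y_l^{[p]}\mod(\fn_i)_Q\otimes\bA,\qquad c_l\in K'\otimes_K\bA.
\]
We have $[D,D^p]=0$, and $[D,y_l^{[p]}]=(\ad y_l)^{p-1}[D,y_l]$ lies in $\fs_Q\otimes\bA$. So $\partial c_l=0$, i.e.\ $c_l\in\bA$. The $p$th power map $K'\otimes_K\bA\to\bA$ is a homeomorphism. By (\ref{eq:jac}), the $p$-curvature of $D-\sum_lc_l^{1/p}y_l$ lies in $(\fn_i)_Q\otimes\bA$. Descending on $i$, we arrive at $D^p\in\fs_Q\otimes\bA$.

\textit{Step 2: making it $p$-nilpotent.} Put $b=D^p$. The elements $(\ad D)^i(u^{p-1}b)=\partial^i(u^{p-1})b$ commute with each other, and $\partial^{p-1}(u^{p-1})=-1$. Hence (\ref{eq:jac}) gives
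\[
(D+u^{p-1}b)^p=(u^{p-1}b)^{[p]}.
\]
As $u$ is nilpotent and $\fn$ acts faithfully on $\fs$, the new $p$-curvature is killed by the $m$th iterate of the $p$-map, for some $m$ independent of $D$.

\textit{Step 3: killing it.} The same computation, with $t$ in place of $u$, applies to any connection $D$ with $p$-curvature $b$. It gives $(D+t^{p-1}b)^p=t^{p(p-1)}b^{[p]}$. After $m$ such corrections, the connection is flat.

Each correction is continuous, preserves connections over $K$, and fixes flat connections. So we have constructed $\Phi$. Now take a connection $D$ over $K$ sufficiently close to $(D_v)_v$. Then $\Phi(D)$ is flat, and $\Phi(D)-D_v$ satisfies the integrality condition of Lemma \ref{lem:extend} relative to $P_v$ for every $v$. Indeed, these conditions define an open subgroup of $\fn_Q\otimes_K\bA$. Thus the lifting over $K$ defined by $\Phi(D)$ extends over the completion of $\fX$ at each point. By spreading out and formal gluing~\cite{mb96}, it extends to a lifting over $\fX$.
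\end{proof}

\begin{thm}\label{thm:proj}
Let $G\onto\oG$ be a surjection of finite $k$-group schemes. Suppose that $G$ is local or that $\Sigma=\emptyset$. Then every $\oG$-torsor over $\fX$ lifts to $G$. In particular, $\pi^{\rm N}(U)$ and $\pi^{\loc}(\fX)$ are projective.
\end{thm}

\begin{proof}
We use induction on the order of the kernel $N$. Replacing $\oG$ by a subgroup and $G$ by its inverse image, we may assume that the torsor defines a surjection $\pi^{\rm N}(U)\onto\oG$. By induction, we may assume that $N$ is a minimal normal subgroup. If $N$ is \'etale, then $G=\oG\times_{\pi_0(\oG)}\pi_0(G)$, and we conclude by the projectivity of $\pi_1^{\et}(U)$. Otherwise $N$ is local of height one. By Lemma \ref{lem:solv}, Proposition \ref{prop:retract} and Lemma \ref{lem:centroid}, only the case $\fs\simeq L^{\oplus d}$ remains. Then $N$ embeds as a normal subgroup into $\mathcal{A}=\uAut(\fs)=\uAut(L)^d\rtimes\mathfrak{S}_d$, and
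\[
G=\oG\times_{\mathcal{A}/N}\mathcal{A}.
\]

Suppose that $L$ is not classical. Let $G^+\subseteq G$ be the stabilizer of the direct sum of the standard filtrations. By Proposition \ref{prop:rigid}, $G=N\cdot G^+$. So $G^+\to\oG$ is a surjection with smaller kernel, and the induction hypothesis applies.

Suppose that $L$ is classical. Then $\mathcal{A}$ and $\mathcal{A}/N$ are smooth with semisimple identity components. If $G$ is local, we replace $\mathcal{A}$ by $\mathcal{A}^0$. It suffices to lift every $\mathcal{A}/N$-torsor to $\mathcal{A}$. Let $B$ be the normalizer in $\mathcal{A}$ of a Borel subgroup, and $\overline{B}=B/(B\cap N)$ its image. Reductions of the torsor to $\overline{B}$ are the sections of a twisted flag variety. Every semisimple group over $K$ is quasi-split, by the theorem of Steinberg and Borel--Springer~\cite[8.6]{bs68}. So there is a section over $K$. It extends over $\fX$, because the flag variety is projective and the stacks $\fX_a$ are regular of dimension one. As $B\cap N$ is solvable, the resulting $\overline{B}$-torsor lifts to $B$ by Lemma \ref{lem:solv}.

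For the last assertion, note that base points lift as well, since $G(k)\to\oG(k)$ is surjective.
\end{proof}

\subsection{Proper solutions}

\begin{prop}\label{prop:proper}
Consider an embedding problem for $\pi^{\loc}(\fX)$ with $G$ finite local, whose kernel $N$ is a minimal normal subgroup other than $\mu_p$. Then it has a proper solution. If $N$ is non-abelian, the proper solutions have at least $\#k$ distinct kernels.
\end{prop}

\begin{proof}
Solutions exist by Theorem \ref{thm:proj}. In the first three cases below, we take a solution $P$ whose image $H$ has maximal order, put $\fb=\Lie(H\cap N)$, and show that $\fb=\fn$. This gives $H=G$.

\textit{Case 1: $N=\alpha(M)$.} All elements of $\fn_P$ are $p$-nilpotent, so Corollary \ref{cor:max} applies.

\textit{Case 2: $\fs$ is classical simple.} Here $\fn=\fs$, and $G$ acts through the adjoint group. Torsors under this group are trivial over $K$~\cite[8.6]{bs68}. So $\fn_P\simeq\fs\otimes K$ is generated by $p$-nilpotent elements, and Corollary \ref{cor:max} applies again.

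\textit{Case 3: $O$ is non-reduced.} Let $E=O_P$ and $y\in\fs_P$. The subspace $Ey$ generates an abelian restricted subalgebra $C_y$. If $\nu\in E\otimes\oK$ is nilpotent, then $\nu y\in C_y\otimes\oK$ is $p$-nilpotent. So $\nu y\in\fb_P\otimes\oK$ by Corollary \ref{cor:max}. It follows that the ideal $\{\nu\in O\,|\,\nu\fs\subseteq\fb\}$ contains the nilradical of $O$. This ideal is stable under $H$, hence under $G=NH$. By Lemma \ref{lem:centroid}, it equals $O$. So $\fs\subseteq\fb$, and $\fb=\fn$.

In Cases 2 and 3, there is $x\in\fn_P$ with $x\notin\langle x^{[p]}\rangle$. In Case 2, take a root vector. In Case 3, some $C_y$ has a nonzero $p$-nilpotent element over $\oK$, and hence is not spanned by $p$th powers. Proposition \ref{prop:enlarge}(2) now gives the assertion on kernels.

\textit{Case 4: $\fs=L$ is non-classical simple.} Let $G^+$ be the stabilizer of the standard filtration. By Proposition \ref{prop:rigid} and Theorem \ref{thm:proj}, there is a solution $P$ with image $H\subseteq G^+$. Choose one for which $|H|$ is maximal. By Corollary \ref{cor:max}, applied to $G^+$ and $N^+$, the algebra $\Lie(H\cap N)_P$ contains all $p$-nilpotent elements of $(L_{(0)})_P$.

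An element of $(L_{(0)})_P$ which acts nilpotently on $V=(\fg_{-1})_P$ is $p$-nilpotent. Indeed, by (G1), a derivation of $\fg$ of degree zero which vanishes on $\fg_{-1}$ is zero. Furthermore, $[\fg_0,\fg_0]_P$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$. In the second case, a symplectic form on $V$ is given by any generator of the twist of the line of invariant forms. These algebras are generated by nilpotent endomorphisms. We conclude that $L^{\dagger}\subseteq\Lie(H\cap N)$.

By the same description, there is $h\in(L_{(0)})_P$ having the eigenvalue $1$ on $V$. Choose $x\in(L_{(-1)})_P$, not in $(L_{(0)})_P$, in the generalized eigenspace of $\ad h$ for the eigenvalue $1$. The algebra $\langle x^{[p]}\rangle$ lies in the generalized eigenspace for the eigenvalue $p\cdot1=0$. Since $\fn_P^+$ is stable under $\ad h$ and does not contain $x$, we get
\[
x\notin\fn_P^++\langle x^{[p]}\rangle.
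\]
Apply Proposition \ref{prop:enlarge} to $G$, $P$ and $x$. It gives a solution with image $H_1\supseteq H$ such that $\Lie(H_1\cap N)\not\subseteq\fn^+$. By Lemma \ref{lem:generate}, this restricted Lie algebra contains $L$, so it equals $\fn$. Thus $H_1=G$, and Proposition \ref{prop:enlarge}(2) completes the proof.
\end{proof}

\begin{thm}\label{thm:EP}
An embedding problem for $\pi^{\loc}(\fX)$ with $G$ finite local has a proper solution if and only if $r(G)\le\gamma+n-1$.
\end{thm}

\begin{proof}
The condition is necessary by Proposition \ref{prop:basic}(2). It is inherited by the quotients of $G$, so for the converse we may assume that the kernel $N$ is a minimal normal subgroup. By Proposition \ref{prop:proper}, only a central $N=\mu_p$ remains, for which we argue as in \cite[Theorem 4.30]{ot19}. Take any solution. If it is not proper, its image is a complement to $N$, so $G\simeq\oG\times\mu_p$ and $r(\oG)<\gamma+n-1$. Hence there is a character $\chi:\pi^{\loc}(\fX)\to\mu_p$ which does not factor through $\oG$. Then $(\overline{\phi},\chi)$ is a proper solution.
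\end{proof}

\section{The isomorphism class of the local fundamental group scheme}\label{sec:iso}

Let $\pi=\pi^{\loc}(\fX)$ and $\pi'=\pi^{\loc}(\fX')$, where $\fX'$ is attached to a second pair $(U',\Sigma')$. Suppose that $r(\pi)=r(\pi')=r$. A \textit{common quotient} is a pro-local group scheme $\Pi$ together with surjections from $\pi$ and $\pi'$. Common quotients are ordered by domination. The \textit{weight} of $\Pi$ is $w(\Pi)=\max(\aleph_0,\dim_kk[\Pi])$. Thus $\Pi$ is the limit of at most $w(\Pi)$ finite quotients, and it has at most $w(\Pi)$ simple modules.

We use the back-and-forth method of Iwasawa, and of Mel'nikov and Chatzidakis (cf.~\cite[Chapters 24 and 25]{fj08}). If $k$ is uncountable, it needs a modification. There are uncountably many quotients to be matched, whereas the spaces $H^1$ in Proposition \ref{prop:basic}(3) have countable dimension. We must therefore exhaust these spaces on both sides at the same time.

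For a $\Pi$-module $M$, let $Z(\Pi,M)$ be the $k$-vector space of crossed homomorphisms $\Pi\to\alpha(M)$. If $\Pi$ is finite, this space is finite dimensional. On the other hand, $Z(\pi,M)$ is the first cohomology group of $\fX$ with coefficients in the twist of $\alpha(M)$ (cf.~\cite[Remark 4.32]{ot19}). So it has countably infinite dimension if $M\ne0$, and the same holds for $\pi'$.

\begin{definition}
A common quotient $\Pi$ is \textit{saturated} if $r(\Pi)=r$ and, for every simple $\Pi$-module $M$, the inclusions of $Z(\Pi,M)$ into $Z(\pi,M)$ and $Z(\pi',M)$ are equalities.
\end{definition}

The limit of a chain of saturated common quotients is saturated, since each of its simple modules comes from a member of the chain.

\begin{lem}\label{lem:saturate}
Let $\Pi$ be a common quotient. Suppose either that $\Pi$ is finite with $r(\Pi)=r$, or that $\Pi/N$ is saturated for some finite normal subgroup $N$. Then $\Pi$ is dominated by a saturated common quotient of the same weight.
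\end{lem}

\begin{proof}
Let $M$ be a simple $\Pi$-module. We claim that $Z(\Pi,M)$ has the same codimension $c(M)\in\{0,\aleph_0\}$ in $Z(\pi,M)$ and in $Z(\pi',M)$. If $\Pi$ is finite, both codimensions are $\aleph_0$. In the second case, both are zero if $N$ acts trivially on $M$. Otherwise $M^N=0$. Choose a finite quotient $\Pi/\Delta$ through which the action on $M$ factors, with $\Delta\cap N=1$. A crossed homomorphism restricts to a $\Pi$-equivariant homomorphism $\Delta\to\alpha(M)$. As $N$ centralizes $\Delta$, the restriction takes values in $\alpha(M^N)=0$. So $Z(\Pi,M)=Z(\Pi/\Delta,M)$ is finite dimensional, and both codimensions are $\aleph_0$. This proves the claim.

For each $M$, choose bases of complements to $Z(\Pi,M)$ on the two sides. They define homomorphisms from $\pi$ and $\pi'$ to
\[
\widetilde{\Pi}=\Bigl(\prod_M\alpha(M)^{c(M)}\Bigr)\rtimes\Pi.
\]
Suppose that the one from $\pi$, say, is not surjective. Then the image of $\Ker(\pi\to\Pi)$ in some finite subproduct corresponds to a proper submodule. By Schur's lemma, a nontrivial linear combination of the basis vectors chosen for some $M$ vanishes on this kernel. It then belongs to $Z(\Pi,M)$, a contradiction.

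So $\widetilde{\Pi}$ is a common quotient. The kernel of $\widetilde{\Pi}\to\Pi$ is pro-unipotent, so the two groups have the same simple modules. Hence $\widetilde{\Pi}$ is saturated by construction, and $w(\widetilde{\Pi})=w(\Pi)$.
\end{proof}

\begin{lem}\label{lem:step}
Let $\Pi$ be a saturated common quotient with $w(\Pi)<\#k$. Let $\pi\onto\Pi_1\onto\Pi$ be a factorization such that $N=\Ker(\Pi_1\to\Pi)$ is a finite minimal normal subgroup. Then $\pi'\to\Pi$ lifts to a surjection onto $\Pi_1$.
\end{lem}

\begin{proof}
Choose a finite quotient $G$ of $\Pi_1$ into which $N$ injects, and put $\oG=G/N$. Then $\Pi_1=G\times_{\oG}\Pi$. So the liftings in question are the solutions of the embedding problem $G\onto\oG$ for $\pi'$.

Suppose that $N$ is abelian, and take a solution by Theorem \ref{thm:proj}. If it is not surjective onto $\Pi_1$, its image is a complement to $N$. Then $\Pi_1$ is $\mu_p\times\Pi$ or $\alpha(M)\rtimes\Pi$ with $M$ simple. As $\Pi_1$ is a quotient of $\pi$, this contradicts the saturation of $\Pi$.

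Suppose that $N$ is non-abelian, hence perfect. Let $F\onto\oG$ be a surjection from a finite group scheme, with kernel $F_0$. Let $F_1,\dots,F_m$ be distinct kernels of surjections $F\to G$ over $\oG$. For $i<m$, the group $F_i$ maps onto $F_0/F_m\simeq N$, by minimality. Taking iterated commutators, we see that $F_1\cap\dots\cap F_{m-1}$ does so too. By induction, $|N|^m\le|F_0|$, so there are only finitely many such kernels. It follows that the proper solutions $\pi'\onto G$ which factor through $\Pi$ have at most $w(\Pi)$ distinct kernels. By Proposition \ref{prop:proper}, some proper solution does not factor through $\Pi$. It maps $\Ker(\pi'\to\Pi)$ onto a nontrivial normal subgroup of $G$ contained in $N$, that is, onto $N$. Hence it defines a surjection onto $\Pi_1$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:iso}
The group schemes $\pi=\pi^{\loc}(\fX)$ and $\pi'=\pi^{\loc}(\fX')$ are isomorphic if and only if $\gamma+n=\gamma'+n'$. In this case, for any surjections $\phi:\pi\onto G$ and $\phi':\pi'\onto G$ with $G$ finite, there is an isomorphism $\theta:\pi\to\pi'$ such that $\phi'\circ\theta=\phi$.
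\end{thm}

\begin{proof}
The condition is necessary by Proposition \ref{prop:basic}(2). Suppose that it holds. It suffices to find a common quotient which dominates the common quotient $G$ and through which every finite quotient of $\pi$ and of $\pi'$ factors. Both groups then map isomorphically onto it. Each of them has at most $\#k$ finite quotients, since a finite torsor is defined by finitely many elements of $k$.

Let $\Pi$ be a finite common quotient and $F$ a finite quotient of $\pi$. The image $\Pi_1$ of $\pi$ in $\Pi\times F$ satisfies $r(\Pi_1)\le r$. By Theorem \ref{thm:EP} for $\pi'$, it can be made into a common quotient dominating $\Pi$. The same holds with $\pi$ and $\pi'$ interchanged. If $k$ is countable, we start from $G$, absorb all the finite quotients in turn, and pass to the limit.

Suppose that $k$ is uncountable. By the preceding paragraph and Lemma \ref{lem:saturate}, $G$ is dominated by a saturated common quotient of countable weight. Now let $\Pi$ be any saturated common quotient with $w(\Pi)<\#k$, and let $F$ be a finite quotient of $\pi$ which does not factor through $\Pi$. The image of $\pi$ in $\Pi\times F$ has a quotient $\Pi_1$ as in Lemma \ref{lem:step}. Lemmas \ref{lem:step} and \ref{lem:saturate} give a saturated common quotient of weight $w(\Pi)$ which dominates $\Pi_1$. When we replace $\Pi$ by it, the image of $\Ker(\pi\to\Pi)$ in $F$ becomes strictly smaller. After finitely many repetitions, $F$ factors through $\Pi$. The same applies to the finite quotients of $\pi'$.

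Enumerate the finite quotients of both groups by the ordinals less than $\#k$, and absorb them successively, taking limits at limit ordinals. At stage $\beta$, the common quotient is saturated and has weight at most $\max(\aleph_0,\#\beta)<\#k$, so the construction continues. The limit of the whole chain is the required common quotient.
\end{proof}

\end{document}
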